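# Regularity of $n$-harmonic maps with free boundary on an arbitrary manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Da Lio and Pigati proved that $\frac12$-harmonic maps from the boundary of a surface into a closed $C^k$ manifold, $k\ge2$, are $C^{k-1,\delta}$. We prove regularity for the corresponding conformally invariant problem in every dimension $n\ge2$ and for every closed $C^{1,1}$ target. No symmetry, minimality, stationarity or extra integrability is assumed. The same theorem gives $C^{1,\beta}$ regularity for all weakly $n$-harmonic maps from $n$-manifolds into closed manifolds, and for all weak solutions of $H$-systems with bounded $H$.

## 1. Introduction

Let $(S,g)$ be a smooth compact Riemannian manifold of dimension $n\ge2$ with boundary, and let $\mathcal N\subset\mathbb R^m$ be a closed (compact, boundaryless) submanifold. For $u\in W^{1-1/n,n}(\partial S,\mathcal N)$ consider the conformally invariant energy
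$$\mathcal E(u)=\min\Big\{\int_S|dU|^n:\ U\in W^{1,n}(S,\mathbb R^m),\ U|_{\partial S}=u\Big\}.$$
Let $\mathcal T_U$ be the space of $\phi\in W^{1,n}\cap L^\infty(S,\mathbb R^m)$ whose trace lies in $T_U\mathcal N$ a.e. We call $u$ *critical* if the minimizer $U$ satisfies the Euler–Lagrange equation
$$\int_S|dU|^{n-2}\langle dU,d\phi\rangle=0\qquad\text{for all }\phi\in\mathcal T_U .$$
For $n=2$ these are the $\frac12$-harmonic maps of [DP].

### Previous results

**Dimension two.** The main theorem of Da Lio and Pigati [DP] states that if $\mathcal N$ is $C^k$, $k\ge2$, then every critical $u$ is $C^{k-1,\delta}$ for all $\delta<1$. It builds on Da Lio–Rivière [DR]; see also Scheven [Sc] and Schikorra [S]. The interior theory is due to Hélein [H] and Rivière [R].

**Dimension $n\ge3$, boundary.** Mazowiecka, Rodiac and Schikorra [MRS] proved $C^{1,\beta}$ regularity of critical maps when $\mathcal N$ is a round sphere. They left general $\mathcal N$ open.

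**Dimension $n\ge3$, interior.** Weakly $n$-harmonic maps are known to be regular for spheres and homogeneous targets (see [TW], [SS]). For general targets, additional hypotheses were needed, such as minimality, $W^{n/2,2}$ regularity [MPS], or a Lorentz condition on the gradient [MS1]. For $H$-systems, Kolasiński [K] recently treated solutions of bounded distortion. Both general problems are recorded as open in [SS] and, in 2026, in [Sch] and [K]. Rivière's theorem on antisymmetric potentials is false for $n\ge3$ [MS2, Sch].

### New results

**Theorem 1.** Let $n\ge2$ and let $\mathcal N$ be $C^{1,1}$. Let $U\in W^{1,n}(S,\mathbb R^m)$ have trace in $\mathcal N$ and satisfy
$$\int_S|dU|^{n-2}\langle dU,d\phi\rangle=\int_SF\cdot\phi\qquad\text{for all }\phi\in\mathcal T_U,\tag{1.1}$$
where $F$ is measurable and, for some constant $L$,
$$|F|\le L|dU|^n,\qquad F\cdot\partial_kU=0\quad(k=1,\dots,n)\qquad\text{a.e.}\tag{1.2}$$
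Then $U\in C^{1,\beta}(S)$ up to the boundary, with $\beta=\beta(n,m)>0$. The statement is local, and $\partial S$ may be empty.

**Corollary 2.** For every $n\ge2$ the following maps are $C^{1,\beta}$.

1. Every critical point of $\mathcal E$ with values in a closed $C^{1,1}$ manifold $\mathcal N$.
2. Every weakly $n$-harmonic map from an $n$-manifold into a closed $C^{1,1}$ submanifold $\mathcal M\subset\mathbb R^m$. This holds in the interior and up to a free boundary on any closed $C^{1,1}$ submanifold $\mathcal N\subset\mathcal M$.
3. Locally, every $W^{1,n}$ weak solution, with values in $\mathbb R^{n+1}$, of $-\Delta_nU=H\,\partial_1U\times\dots\times\partial_nU$ with $H$ bounded and measurable.

Here $\Delta_nU=\operatorname{div}(|\nabla U|^{n-2}\nabla U)$. For $n\ge3$ even $n$-harmonic functions need not be $C^2$. For $n=2$, a classical bootstrap turns Theorem 1 into the following statement, which contains the theorem of [DP].

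**Theorem 3.** Let $n=2$, $k\ge2$, and let $u$ be critical. If $\mathcal N$ is $C^{k-1,1}$, then $u\in W^{k,p}(\partial S)$ for all $p<\infty$. If $\mathcal N$ is $C^{k,\delta}$ with $0<\delta<1$, then $u\in C^{k,\delta}(\partial S)$.

### Method

We first prove a decay inequality whose error term bounds the flux by a *superlinear* power of the energy (§3). Superlinearity makes the set of large gradients small in $(n-1)$-dimensional content. Cutting this set out gives a Pohozaev identity whose errors can be summed over arbitrarily many scales (§4). It follows that blow-up limits have no point sources (§5). Hence the best constant in front of the error term is zero (§6).

Several ingredients are borrowed. Pohozaev identities on necks go back to Sacks–Uhlenbeck [SU]. Concentration functions and the extraction of atoms come from Lions [L]. Extension from a good set follows Acerbi–Fusco [AF], and gradient bounds by comparison are in the spirit of [KM]. Reflection at a free boundary is used in [Sc] and [MRS]. The ODE in §3, which replaces Hélein's moving frame, is the tractrix or "bicycle" equation [FLT].

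## 2. The local problem

We write $B_r=B(0,r)$ and $\mathcal A(p)=|p|^{n-2}p$. Unless stated otherwise, constants depend only on $n$ and $m$.

On a ball $B\subset\mathbb R^n$ of radius $R$, consider $u\in W^{1,n}(B,\mathbb R^m)$, a symmetric $m\times m$ matrix field $\Theta\in W^{1,n}$, and a symmetric Lipschitz $n\times n$ matrix field $\Gamma$. Put
$$\rho=|\nabla u|,\quad E=\int_B\rho^n,\quad \kappa=\operatorname{Lip}\Gamma,\quad \varepsilon=\|\Theta-I\|_\infty+\|\Gamma-I\|_\infty+R\kappa,$$
$$W(x,p)=\tfrac1n|\Theta p\,\Gamma|^n,\quad \theta=\Theta\nabla u\,\Gamma,\quad \sigma=\partial_pW(x,\nabla u)=|\theta|^{n-2}\Theta\theta\Gamma,\quad \Omega_k=\Theta^{-1}\partial_k\Theta .$$
Let $\sigma^i$ be the columns of $\sigma$. We call $u$ a **solution with constant $L$** if $\varepsilon\le\frac12$ and
$$-\operatorname{div}\sigma=f,\qquad |f|\le L\rho^n,\qquad|\nabla\Theta|\le L\rho,\tag{2.1}$$
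$$f\cdot\partial_ku+\sum_i\sigma^i\cdot\Omega_k\partial_iu=0\quad\text{a.e.},\qquad k=1,\dots,n.\tag{2.2}$$
Test functions in $W^{1,n}_0\cap L^\infty$ are allowed in (2.1). The sum in (2.2) is the part of $(\partial_{x_k}W)(x,\nabla u)$ that comes from $\Theta$. In the interior problem $\Theta=I$; a nonconstant $\Theta$ arises from reflection at the boundary.

**Theorem 4.** There are $\varepsilon_0,\beta,C>0$ such that every solution on $B_1$ with $L\le1$ and $\varepsilon+E\le\varepsilon_0$ satisfies $\|\nabla u\|_{C^{0,\beta}(B_{1/4})}\le CE^{1/n}$.

We use the inequality $(\mathcal A(p)-\mathcal A(p')):(p-p')\ge c|p-p'|^n$ and three published results.

**(F1)** [U] There is $\beta_0>0$ such that every $h\in W^{1,n}(B_r,\mathbb R^m)$ with $\Delta_nh=0$ satisfies
$$\|\nabla h\|_{L^\infty(B_{r/2})}+r^{\beta_0}[\nabla h]_{C^{0,\beta_0}(B_{r/2})}\le Cr^{-1}\|\nabla h\|_{L^n(B_r)}.$$
By linear changes of variables, the same holds for minimizers of $\int W$ when $\Theta,\Gamma$ are constant.

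**(F2)** [IS] Let $0<\delta\le\frac14$, $q=n-\delta$ and $\hat q=q/(1-\delta)$. For $z\in W_0^{1,q}$ on a ball there is $\phi\in W_0^{1,\hat q}$ with
$$\big\||\nabla z|^{-\delta}\nabla z-\nabla\phi\big\|_{\hat q}\le C\delta\|\nabla z\|_q^{1-\delta},$$
where $C$ is independent of $\delta$. Note that $\hat q>n$ and that $\hat q$ is dual to $q/(n-1)$.

**(F3)** [St, Ch. VI] A $C^{0,\alpha}$ function on a compact set $G$ has a bounded $C^{0,\alpha}$ extension $w$, smooth off $G$, with $|\nabla w|\le C\operatorname{dist}(\cdot,G)^{\alpha-1}$. The bounds are proportional to the original norm. Also, a pair $(R_0,R_1)$ on $G$ with $R_1$ Lipschitz and $|R_0(z)-R_0(y)-R_1(y)(z-y)|\le C|z-y|^2$ is the 1-jet of a $C^{1,1}$ map.

Fix
$$\gamma=\frac1{3n},\qquad \nu=\frac{n-1}{1+\gamma},\qquad \frac1{1+\gamma}<\alpha<1 .$$
Then $p_1:=\alpha(n-1)/\nu>1$ and $(1-\alpha)n<1$. For the exponent $q$ chosen in the next lemma, put
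$$a(x,r)=a_u(x,r)=\Big(r^{q-n}\int_{B(x,r)}|\nabla u|^q\Big)^{1/q}.$$
If $B(x,r)\subset B(y,R)$, then $a(x,r)\le(R/r)\,a(y,R)$.

**Lemma 2.1.** There are $\tau\in(0,\frac18)$ and $q\in[n-\frac14,n)$ with the following property. If $v\in W^{1,q}(B_1,\mathbb R^m)$ and $|\int\mathcal A(\nabla v):\nabla\phi|\le\Xi\|\nabla\phi\|_{\hat q}$ for all $\phi\in C_c^\infty(B_{1/2})$, then
$$a_v(0,\tau)\le\tfrac12\tau^\alpha a_v(0,1)+C\,\Xi^{1/(n-1)}.$$

*Proof.* Write $a=a_v(0,1)$ and $q=n-\delta$. Choose $R\in(\frac14,\frac12)$ such that $v|_{\partial B_R}$ has $W^{1,n-1/4}$ seminorm at most $Ca$. This space embeds in $W^{1-1/n,n}(\partial B_R)$. So the $n$-harmonic extension $h$ of $v|_{\partial B_R}$ satisfies $\|\nabla h\|_n\le Ca$.

Apply (F2) to $z=v-h$ on $B_R$. Then
$$c\|\nabla z\|_q^q\le\int(\mathcal A(\nabla v)-\mathcal A(\nabla h)):|\nabla z|^{-\delta}\nabla z\le C(\Xi+\delta a^{n-1})\|\nabla z\|_q^{1-\delta}.$$
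With (F1) this gives
$$a_v(0,\tau)\le C\tau a+C\tau^{-1}\big(\delta^{1/(n-1)}a+\Xi^{1/(n-1)}\big),$$
where $C$ is independent of $\tau$ and $\delta$. Choose $\tau$ small, and then $\delta$. ∎

Fix these $\tau$ and $q$. Fix also $\nu_1$ with $\nu<\nu_1<\min\{n-1,\,n\nu/q\}$, and put $p_2=(n-1)/\nu_1>1$.

## 3. A superlinear decay inequality

**Proposition 3.1.** If $u$ is a solution on $B_1$ with $L\le1$ and $\varepsilon+E$ small enough, then
$$a(0,\tau)\le\tau^\alpha a(0,1)+CE^{1/\nu}.$$

*Proof.* Assume $E>0$. Put $a=a(0,1)$, $\lambda=E^\gamma$ and $\omega=E^{2\gamma}$, so that $\lambda\omega=E^{1/n}$. Let $\Pi(y)=I-y\otimes y$.

**Step 1.** We construct $Y\in W^{1,n}(B_1,\mathbb R^m)$ with $|Y|\le1$ and
$$\nabla Y=\lambda^{-1}\Pi(Y)\Theta\nabla u+e,\qquad\|e\|_n\le C\omega^2,\qquad\|Y\|_s\le C_s\omega\quad(s<\infty).\tag{3.1}$$

Subtract from $u$ its mean. Extend $u$ and $\Theta$ to $\mathbb R^n$ so that $\Theta$ is bounded and $\|u\|_{W^{1,n}}+\|\nabla\Theta\|_n\le CE^{1/n}$. Let $M$ be the Hardy–Littlewood maximal function of $E^{-1/n}(|u|+|\nabla u|+|\nabla\Theta|)$. Then $\|M\|_n\le C$.

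With a standard mollifier $\varphi_t$, put $u_t=(1-t)\,u*\varphi_t$ and $\Theta_t=\Theta*\varphi_t$ for $0<t\le1$. Then
$$|\nabla_{x,t}u_t|+|\nabla_{x,t}\Theta_t|\le CE^{1/n}\min\{M,1/t\}\le C\lambda k,\qquad k(x,t):=\frac{\omega}{t+1/M(x)}.$$
For each $x$ solve, backwards in $t$,
$$\partial_tY_t=\lambda^{-1}\Pi(Y_t)\Theta_t\,\partial_tu_t,\qquad Y_1=0.$$
The function $1-|Y_t|^2$ satisfies a linear homogeneous ODE, so $|Y_t|<1$. Thus $Y_t$ exists and is smooth for $0<t\le1$.

Let $e_t=\nabla Y_t-\lambda^{-1}\Pi(Y_t)\Theta_t\nabla u_t$, so that $e_1=0$. In $\partial_te_t$ the terms containing $\partial_t\nabla u_t$ cancel. Since $|\nabla Y_t|\le|e_t|+Ck$ and $|\partial_tY_t|\le Ck$, the remaining terms give
$$|\partial_te_t|\le Ck|e_t|+Ck^2.$$
By Gronwall's inequality, for small $\omega$,
$$|e_t|\le C\omega^2\int_0^\infty\frac{(1+sM)^{C\omega}}{(s+1/M)^2}\,ds\le C\omega^2M.$$
Moreover $\int_0^1|\partial_tY_t|\,dt\le C\omega\log(1+M)$. Hence, as $t\to0$, $Y_t$ converges a.e. and weakly in $W^{1,n}(B_1)$ to a map $Y$ satisfying (3.1).

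**Step 2.** Put
$$X=\Theta^{-1}Y,\qquad b_i=Y\cdot\Theta\partial_iu,\qquad z_i=\Theta^{-1}\Pi(Y)\Theta\partial_iu,$$
so that $\partial_iu=b_iX+z_i$. We claim that
$$Q:=f\cdot X+\sum_k\sigma^k\cdot\Omega_kX\quad\text{satisfies}\quad|Q|\le C\rho^{n-1}|z|.\tag{3.2}$$
This is clear where $|z|\ge\rho/2$. Elsewhere $|b|\ge c\rho$. Let $b^i=\sum_j(\Gamma^2)_{ij}b_j$. Then $\sigma^i=b^i|\theta|^{n-2}\Theta^2X+O(\rho^{n-2}|z|)$, and therefore
$$b^k\sigma^i=b^i\sigma^k+O(\rho^{n-1}|z|).$$
Multiply (2.2) by $b^k$, sum over $k$, and insert $\partial_iu=b_iX+z_i$. This gives $(\sum_ib^ib_i)\,Q=O(\rho^{n+1}|z|)$, which proves (3.2).

**Step 3.** Let $\chi=1-|Y|^2$ and $D=|\theta|^{n-2}\,\theta:\Pi(Y)\theta$. Since $\chi I\le\Pi(Y)\le I$,
$$D\ge c\rho^{n-2}|z|^2,\qquad D\ge c\chi\rho^n.$$
In particular $|Q|\le D/(2\lambda)+C\lambda\rho^n$.

Test (2.1) with $\zeta X$, where $\zeta\ge0$ is a cutoff equal to $1$ on $B_{1/2}$. Since $\partial_kX=\Theta^{-1}\partial_kY-\Omega_kX$, we get
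$$\lambda^{-1}\int\zeta D\le\int\zeta|Q|+C\int\rho^{n-1}(|Y|+|e|).$$
By (3.1), $\int\rho^{n-1}|Y|\le C\omega a^{n-1}$ and $\int\rho^{n-1}|e|\le CE^{1-1/n}\omega^2=CE^{1+\gamma}$. Absorbing $D/(2\lambda)$ gives
$$\lambda^{-1}\int_{B_{1/2}}\chi\rho^n\le C(\omega a^{n-1}+E^{1+\gamma}).$$
Since $\Pi(Y)Y=\chi Y$, we have $|\nabla\chi|\le C\lambda^{-1}\chi\rho+2|e|$. Hence
$$\int_{B_{1/2}}\big(\chi\rho^n+\rho^{n-1}|\nabla\chi|\big)\le C(\omega a^{n-1}+E^{1+\gamma}).\tag{3.3}$$

**Step 4.** Let $\phi\in C_c^\infty(B_{1/2})$. Test (2.1) with $\chi\phi$. By (3.3) and $\|\phi\|_\infty\le C\|\nabla\phi\|_{\hat q}$,
$$\Big|\int\chi\sigma:\nabla\phi\Big|\le C(\omega a^{n-1}+E^{1+\gamma})\|\nabla\phi\|_{\hat q}.$$
Also $|\chi\sigma-\mathcal A(\nabla u)|\le C(\varepsilon+|Y|^2)\rho^{n-1}$. By (3.1), the set $\{|Y|^2>\omega\}$ has measure at most $C_s\omega^{s/2}$ for every $s<\infty$. Taking $s$ large, Hölder's inequality gives
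$$\big\||Y|^2\rho^{n-1}\big\|_{\frac q{n-1}}\le\omega a^{n-1}+E^{1-\frac1n}\big|\{|Y|^2>\omega\}\big|^{(n-1)(\frac1q-\frac1n)}\le\omega a^{n-1}+CE^2.$$
So Lemma 2.1 applies with $\Xi=C(\varepsilon+\omega)a^{n-1}+CE^{1+\gamma}$. Since $(1+\gamma)/(n-1)=1/\nu$, the proposition follows. ∎

## 4. Solutions controlled by a measure

A finite, absolutely continuous measure $\mu\ge0$ **controls** a solution $u$ on $B$ if
$$a(x,\tau r)\le\tau^\alpha a(x,r)+\mu(B(x,r))^{1/\nu}\qquad\text{for all }B(x,r)\subset B.\tag{4.1}$$

To *rescale $B(x,r)$ with amplitude $A>0$* means to pass to $\tilde u(y)=u(x+ry)/A$. This is a solution with $\tilde L=AL$ and $\tilde\kappa=r\kappa$, and $\varepsilon$ does not increase. The quantities $a$ are divided by $A$, and $\tilde u$ is controlled by $\tilde\mu(Z)=A^{-\nu}\mu(x+rZ)$.

Iterating (4.1) gives, for $B(x,R)\subset B$ and $r\le R$,
$$a(x,r)\le C(r/R)^\alpha a(x,R)+C\mu(B(x,R))^{1/\nu}.\tag{4.2}$$
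Since $\alpha<1$, it also gives
$$a(x,r)\le C(r/R)^\alpha\big(a(x,R)+R\big)\quad\text{if }\mu(B(x,t))\le t^\nu\text{ for all }t\in[r,R].\tag{4.3}$$

**In the rest of this section, $u$ is a solution on $B_1$ controlled by $\mu$, and $a(0,1)\le1$.** We write $\|\mu\|=\mu(B_1)$. No constant depends on $E$.

### Excision

Let $b\in\{\nu,\nu_1\}$ and let $\|\mu\|$ be small. For $x\in\overline B_{1/2}$ put
$$r(x)=\sup\{t\le\tfrac12:\ \mu(B(x,t))>t^b\},\qquad\sup\emptyset=0.$$
Then $r(x)^b\le\mu(B(x,r(x)))\le\|\mu\|$. Vitali's lemma gives disjoint balls $B(x_i,r_i)$, with $r_i=r(x_i)>0$, whose fivefold enlargements cover $\{r(x)>0\}$. Disjointness gives $\sum r_i^b\le\|\mu\|$, and hence
$$\sum_ir_i^{s}\le\|\mu\|^{s/b}\qquad(s\ge b).\tag{4.4}$$

Choose $\hat r_i\in(5r_i,6r_i)$ at which the monotone function $t\mapsto\int_{B(x_i,t)}|\sigma|$ has derivative at most $Ca(x_i,6r_i)^{n-1}$. Put
$$D_i=B(x_i,\hat r_i),\qquad G=\overline B_{1/2}\setminus\bigcup_iD_i.$$
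The set $G$ is compact, it is nonempty by (4.4), and $r(x)=0$ on $G$. For $\phi\in W_0^{1,n}\cap L^\infty(B_{1/2})$ we have
$$\Big|\int_G(\sigma:\nabla\phi-f\cdot\phi)\Big|\le C\|\phi\|_\infty\sum_ia(x_i,6r_i)^{n-1}.\tag{4.5}$$
To see this, test (2.1) with $\phi\prod_{i\le N}\min\{1,\operatorname{dist}(\cdot,D_i)/t\}$, let $t\to0$, and then let $N\to\infty$.

**Lemma 4.1 (approximation).** For $\phi\in C_c^\infty(B_{1/4})$,
$$\Big|\int\sigma:\nabla\phi\Big|\le C(L+\|\mu\|^{p_1})\|\nabla\phi\|_\infty.\tag{4.6}$$
Moreover there is a map $h$ with $\|\nabla h\|_{C^{0,\beta_0}(B_{1/8})}\le C$ and
$$\|\nabla u-\nabla h\|_{L^q(B_{1/8})}\le C(\|\mu\|+L+\kappa)^{1/n^2}.\tag{4.7}$$

*Proof.* We may assume that $L+\|\mu\|$ is small, since otherwise both claims are trivial with $h=0$. Use excision with $b=\nu$. By (4.3), $a(x,r)\le Cr^\alpha$ for $x\in G$ and $r\le\frac12$, and $a(x_i,6r_i)\le Cr_i^\alpha$. By (4.4),
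$$\sum_ia(x_i,6r_i)^{n-1}+\int_{\bigcup D_i}|\sigma|\le C\|\mu\|^{p_1},\qquad\int_{\bigcup D_i}\rho^q\le C\|\mu\|.\tag{4.8}$$

Use precise representatives, and subtract from $u$ its mean. Poincaré's inequality and telescoping of averages give $\|u\|_{C^{0,\alpha}(G)}\le C$ and $\operatorname{osc}_G\Theta\le CL$. Let $w$ be the extension of $u|_G$ from (F3). On $D_i$ we have $\operatorname{dist}(\cdot,G)\ge\operatorname{dist}(\cdot,\partial D_i)$. Since $(1-\alpha)n<1$,
$$\int_{B_{1/2}\setminus G}|\nabla w|^n\le C\sum_ir_i^{\alpha n}\le C\|\mu\|.\tag{4.9}$$
On almost every line parallel to an axis, $w-u$ is continuous, vanishes on $G$, and is locally absolutely continuous off $G$ with integrable derivative. It is therefore absolutely continuous on that line. Thus $w\in W^{1,n}(B_{1/2})$ and $\nabla w=\nabla u$ a.e. on $G$.

Take $\phi=\zeta w$ in (4.5), with a cutoff $\zeta\ge0$ equal to $1$ on $B_{1/4}$. This gives $\int_G\zeta\rho^n\le C+CL\int_G\zeta\rho^n$, so
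$$\int_{G\cap B_{1/4}}\rho^n\le C.\tag{4.10}$$
Now (4.6) follows from (4.5), (4.8) and (4.10).

Fix $x_0\in G$. Let $h$ minimize $\int_{B_{1/4}}W(x_0,\nabla h)$ with boundary values $w$. Then $\|\nabla h\|_n\le C$ by (4.9) and (4.10), so (F1) gives the Hölder bound on $\nabla h$. Also $|h|\le C$, because projecting $\Theta(x_0)h$ onto a ball does not increase the energy. By monotonicity,
$$c\|\nabla(w-h)\|_n^n\le\int_{B_{1/4}}\partial_pW(x_0,\nabla w):\nabla(w-h).$$
The part of the integral off $G$ is at most $C\|\mu\|^{1-1/n}$ by (4.9). On $G$, replacing $\partial_pW(x_0,\nabla w)$ by $\sigma$ costs at most $C(L+\kappa)$. What remains is at most $C(L+\|\mu\|)$ by (4.5) and (4.10). Finally $\|\nabla(u-w)\|_{L^q(B_{1/2})}\le C\|\mu\|^{1/n}$ by (4.8) and (4.9). This proves (4.7). ∎

Let $(\nabla u)_{x,r}$ denote the mean of $\nabla u$ on $B(x,r)$, and put
$$\operatorname{Exc}(x,r)=\Big(r^{-n}\int_{B(x,r)}|\nabla u-(\nabla u)_{x,r}|^q\Big)^{1/q}.$$

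**Lemma 4.2 (gradient bound).** There is $\beta>0$ with the following property. Let $L\le1$, $x\in\overline B_{1/2}$ and $r_*\ge0$. If $\mu(B(x,t))\le t^{\nu_1}$ for $r_*<t\le\frac12$, then
$$a(x,r)\le Cr,\qquad\operatorname{Exc}(x,r)\le Cr^\beta\qquad(r_*<r\le\tfrac12).$$

*Proof.* Put $N(r)=\sup_{r\le t\le1/2}(1+a(x,t)/t)$, which is finite. For $t>r_*$, rescale $B(x,t)$ with amplitude $A=t+a(x,t)$. By (4.3), $A\le Ct^\alpha$. So the rescaled solution satisfies
$$\|\tilde\mu\|+\tilde L+\tilde\kappa\le t^{\nu_1-\nu}+Ct^\alpha+t.$$
By (4.7) there is a fixed $\beta_1>0$ such that
$$\operatorname{Exc}(x,r)\le CN(r)\big[(r/t)^{\beta_0}+(t/r)^2t^{\beta_1}\big]\qquad(r_*<r\le t/8).$$
For small $r$, choose $t$ with $r=t^{1+\beta_1/4}$. This gives $\operatorname{Exc}(x,r)\le CN(r)r^\beta$ for a fixed $\beta>0$.

Sum the differences of the means of $\nabla u$ over dyadic radii between $r$ and a small fixed radius $r_1$. This yields $N(r)\le C(r_1)+Cr_1^\beta N(r)$. Choose $r_1$ with $Cr_1^\beta\le\frac12$. Both claims follow, since they are trivial for radii bounded below. ∎

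For a vector field $\xi$ put
$$T[\xi]=\sigma:(\nabla u\,\nabla\xi)-W(x,\nabla u)\operatorname{div}\xi.$$

**Lemma 4.3 (approximate stationarity).** There is a constant $C_*$ such that, if $L\le1$,
$$\int_{B_{1/2}\cap\{\rho>C_*\}}\rho^q\le C\|\mu\|^{n/\nu_1}.\tag{4.11}$$
Moreover, if $Z$ is measurable with $\{\rho\le C_*\}\subset Z\subset\{\rho\le\Lambda\}$, and $\xi\in C_c^\infty(B_{1/4},\mathbb R^n)$, then
$$\Big|\int_ZT[\xi]\Big|\le C_\Lambda\big(\|\mu\|^{p_2}+\kappa\big)\|\nabla\xi\|_\infty.\tag{4.12}$$

The right side of (4.12) has no term of size $L$. This is what will allow summation over many scales.

*Proof.* Both claims are trivial unless $\|\mu\|$ is small. Use excision with $b=\nu_1$. By Lemma 4.2, $a(x,r)\le Cr$ for $x\in G$, and $a(x_i,6r_i)\le Cr_i$. Hence $\rho\le C_*$ a.e. on $G$, and (4.11) follows from (4.4).

The restrictions of $u$ and $\Theta$ to $G$ are $C$-Lipschitz. Let $w$ and $\hat\Theta$ be Lipschitz extensions, and put $\hat W(x,p)=\frac1n|\hat\Theta p\,\Gamma|^n$. Almost everywhere on $G$, the maps $w,\hat\Theta$ and their gradients agree with $u,\Theta$ and their gradients.

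Normalize $\|\nabla\xi\|_\infty=1$. Put $\Phi_t=\mathrm{id}+t\xi$, $w_t=w\circ\Phi_t$ and $\Sigma=\sum r_i^{n-1}\le\|\mu\|^{p_2}$. Since $\|w_t-w\|_\infty\le C|t|$, convexity in $p$ and (4.5) give
$$\int_G\big[\hat W(x,\nabla w_t)-\hat W(x,\nabla w)\big]\ge\int_G\sigma:\nabla(w_t-w)\ge\int_Gf\cdot(w_t-w)-C|t|\Sigma.\tag{4.13}$$
By a change of variables,
$$\int_G\hat W(x,\nabla w_t)=\int_{\Phi_t(G)}\hat W\big(\Phi_t^{-1}y,\ \nabla w(y)\,\nabla\Phi_t(\Phi_t^{-1}y)\big)\det\nabla\Phi_t^{-1}(y)\,dy.$$
The integrand is bounded. Also $|\Phi_t(D_i)\triangle D_i|\le C|t|r_i^{n-1}$. Indeed, for $|t|\le r_i$ this set lies within distance $|t|$ of $\partial D_i$, and for $|t|>r_i$ its volume is at most $Cr_i^n$. So replacing $\Phi_t(G)$ by $G$ costs at most $C|t|\Sigma$.

Now divide (4.13) by $|t|$ and let $t\to0^\pm$. Dominated convergence gives
$$\Big|\int_G\Big(T[\xi]-\sum_k\xi^k\big[(\partial_{x_k}\hat W)(x,\nabla u)+f\cdot\partial_ku\big]\Big)\Big|\le C\Sigma.$$
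By (2.2), the square bracket is $O(\kappa)$ a.e. on $G$. Finally, $G\subset Z$ up to a null set, and $\int_{Z\setminus G}|T[\xi]|\le C\Lambda^n\sum r_i^n\le C\Lambda^n\Sigma$. ∎

## 5. Limits have no point sources

A sequence of solutions $u_j$ on a ball $B$, controlled by measures $\mu_j$, is **admissible** if $L_j\to0$, $\varepsilon_j\to0$, and $\|\nabla u_j\|_{L^q(B)}$ and $\mu_j(B)$ are bounded. It is admissible on $\mathbb R^n$ if on each ball some tail of it is admissible. It **converges to $(v,\mu)$** if $\nabla u_j\to\nabla v$ in $L^q_{\rm loc}$ and $\mu_j\to\mu$ against compactly supported continuous functions. We write $a_j=a_{u_j}$.

**Lemma 5.1.** Every admissible sequence has a convergent subsequence. For each limit, $-\Delta_nv$ is a locally finite atomic measure:
$$-\Delta_nv=\sum_xc_x\delta_x,\qquad|c_x|\le C\mu(\{x\})^{1+\gamma}.\tag{5.1}$$
Moreover,
$$\limsup_{r\to0}a_v(x,r)\le C\mu(\{x\})^{1/\nu}.\tag{5.2}$$
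The constants in (5.1) and (5.2) depend only on $n$ and $m$.

*Proof.* Pass to a subsequence along which $\mu_j$ converges. Fix a compact set $K\subset B$. Constants $C'$ may depend on $K$ and on the sequence. By (4.2), $a_j(x,s)\le C'$ for $x$ near $K$ and $s$ small.

*Compactness.* Cover $K$ by balls $B(x_k,s/8)$ such that the balls $B(x_k,s)$ have bounded overlap. Rescale $B(x_k,s)$ with amplitude $A_{jk}=s+a_j(x_k,s)$ and apply (4.7). We obtain maps $h_{jk}$ whose gradients, for fixed $s$, are bounded in $C^{0,\beta_0}$, and
$$\|\nabla u_j-\nabla h_{jk}\|_{L^1(B(x_k,s/8))}\le Cs^n\,\frac{A_{jk}}s\,\big(s^{-\nu}\mu_j(B(x_k,s))+o(1)\big)^{1/n^2}$$
as $j\to\infty$. We have $\sum_ks^n(A_{jk}/s)^q\le C'$ and $1/q+1/n^2<1$. By Hölder's inequality, the sum of these errors is at most $C'(s^{n-\nu}+o(1))^{1/n^2}$. Since $s$ is arbitrary, the Arzelà–Ascoli theorem shows that $(\nabla u_j)$ is precompact in $L^1(K)$.

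Next rescale a fixed ball $B(x,r)\subset B$ with a large amplitude $A$. By (4.11),
$$\limsup_j\int_{B(x,r/2)\cap\{\rho_j>C_*A/r\}}\rho_j^q\le C'A^{q-n\nu/\nu_1}.$$
The right side tends to $0$ as $A\to\infty$. Thus $\rho_j^q$ is locally equi-integrable, and a subsequence of $(\nabla u_j)$ converges in $L^q_{\rm loc}$. In particular $\sigma_j\to\mathcal A(\nabla v)$ in $L^1_{\rm loc}$.

*The limit equation.* Rescale (4.6) with a fixed large amplitude and let $j\to\infty$. This gives
$$|\langle\Delta_nv,\phi\rangle|\le C's\|\nabla\phi\|_\infty\,\mu(\overline B(x,s))^{p_1}\qquad\text{for }\phi\in C_c^\infty(B(x,s/4)).$$
For a general $\phi$ supported in $K$, use a partition of unity at scale $s$. With $K'$ a compact neighbourhood of $K$, we get
$$|\langle\Delta_nv,\phi\rangle|\le C'\int_{K'}\big(|\phi(x)|+s\|\nabla\phi\|_\infty\big)\,\mu(\overline B(x,2s))^{p_1-1}\,d\mu(x).$$
As $s\to0$, the right side tends to $C'\sum_x|\phi(x)|\,\mu(\{x\})^{p_1}$. So $\Delta_nv$ is a locally finite atomic measure.

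To get (5.2), pass to the limit in (4.2), let $r\to0$, and then let $R\to0$. Testing with cutoffs shrinking to $x$ gives $|c_x|\le C\limsup_{r\to0}a_v(x,r)^{n-1}$. This proves (5.1). ∎

**Lemma 5.2.** Let an admissible sequence on $\mathbb R^n$ converge to $(v,\mu)$, with $\operatorname{supp}\mu\subset\{0\}$ and $\sup_ra_v(0,r)<\infty$. Then $v=\ell\log|x|+\text{const}$, where $\ell\in\mathbb R^m$ is determined by $c_0=-|\mathbb S^{n-1}|\,|\ell|^{n-2}\ell$.

*Proof.* In this proof constants may depend on $v$. Applying (4.11) on the balls $B(x,|x|/2)$ gives $|\nabla v|\le C/|x|$. So, in the variable $t=\log|x|$, $v$ is a Lipschitz $n$-harmonic map on the cylinder $\mathbb R\times\mathbb S^{n-1}$.

Put $z=v-\ell t$ and $V=\mathcal A(dv)-\mathcal A(\ell\,dt)$. The field $V$ is divergence free. Its flux through almost every cross-section is zero, because $v$ and $\ell\log|x|$ have the same source. Let $s=2$ if $\ell\ne0$, and $s=n$ if $\ell=0$. Since $dv$ is bounded,
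$$V:dz\ge c|dz|^s,\qquad|V|\le C|dz|^{s-1}.$$

Let $I(T)=\int_{|t|<T}|dz|^s$. Test with $\zeta(t)z$, where $\zeta=1$ on $[-T,T]$ and $\zeta$ decreases linearly to $0$ on the two adjacent unit intervals. Since the flux vanishes, we may subtract the mean of $z$ on each of these two end pieces. Poincaré's inequality then gives
$$I(T)\le C\big(I(T+1)-I(T)\big).$$
So $I$ either vanishes or grows exponentially. Since $I(T)\le CT$, it vanishes. ∎

**Proposition 5.3.** Every limit of an admissible sequence satisfies $\Delta_nv=0$.

*Proof.* Let $K_*$ be the least constant such that $|c_x|\le K_*\mu(\{x\})^{1+\gamma}$ for all limits of all admissible sequences and all points $x$. It is finite by Lemma 5.1. We show that $K_*=0$. We pass to subsequences without comment.

We use the following diagonal construction twice. Suppose that an admissible sequence converges to $(v,\mu)$. Let $R_k\to0$, or let $R_k\to\infty$ if the domain is $\mathbb R^n$. Rescale $B(0,R_k)$ with amplitude $1$, and suppose that the rescalings of $\nabla v$ and $\mu$ are locally bounded in $L^q$ and in mass. If $j_k\to\infty$ fast enough, the corresponding rescalings of $(u_{j_k},\mu_{j_k})$ are admissible on $\mathbb R^n$, and they have the same limits as the rescalings of $(v,\mu)$.

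**Step 1: the outer scale.** Take any limit and any atom of its measure, and let $c$ be the source there. By translating and changing the amplitude, we may assume that the atom is at $0$ and has mass $1$. This does not change the ratio $|c|/\mu(\{0\})^{1+\gamma}$, because $\nu(1+\gamma)=n-1$.

By (5.2) and the diagonal construction with $R_k\to0$, we get an admissible sequence on $\mathbb R^n$, still written $(u_j,\mu_j)$, that converges to $(v,\delta_0)$, where
$$-\Delta_nv=c\,\delta_0,\qquad\sup_ra_v(0,r)\le C.$$
By Lemma 5.2, $v=\ell\log|x|+\text{const}$. By (4.2) there is $A=A(n,m)$ such that, for large $j$,
$$a_j(x,r)\le A\qquad\text{for all }B(x,r)\subset B_4.\tag{5.3}$$

**Step 2: the inner scale.** Fix $\eta\in(0,\frac12)$. Since $\mu_j$ is absolutely continuous, the function $r\mapsto\max_{|x|\le1}\mu_j(B(x,r))$ is continuous and vanishes at $r=0$. Let $r_j>0$ be the first radius at which it equals $1-\eta$, and let $x_j$ attain the maximum. Since $\mu_j\to\delta_0$, we have $r_j\to0$ and $x_j\to0$.

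Translate so that $x_j=0$. The limit $(v,\delta_0)$ is unchanged, (5.3) holds for balls in $B_3$, and
$$\mu_j(B_3\setminus B_{r_j})\to\eta.\tag{5.4}$$

The rescalings $u_j(r_j\,\cdot)$ are admissible on $\mathbb R^n$. Let $(v',\mu')$ be a limit, with sources $c'_y$. Then $\mu'(\mathbb R^n)\le1$. By the choice of $r_j$, every atom of $\mu'$ has mass at most $1-\eta$. So $c'=\sum_yc'_y$ converges absolutely, and
$$|c'|\le K_*\sum_y\mu'(\{y\})^{1+\gamma}\le K_*(1-\eta)^\gamma.\tag{5.5}$$

We have $a_{v'}\le A$ on all balls. Apply the diagonal construction with $R_k\to\infty$. The rescalings of $\mu'$ tend to $\mu'(\mathbb R^n)\delta_0$, and those of $-\Delta_nv'$ tend to $c'\delta_0$. By Lemma 5.2, we obtain radii $s_j\to0$ with $s_j/r_j\to\infty$ such that $u_j(s_j\,\cdot)$ converges to $\ell'\log|x|$, the logarithm with source $c'$.

**Step 3: comparison of the two scales.** Both $|c|$ and $|c'|$ are at most $K_*$. So we can fix $\Lambda=\Lambda(n,m)$ larger than $3AC_*$, $|\ell|$ and $|\ell'|$. Fix a radial $\psi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. Put
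$$Z_j=\{|x|\rho_j\le\Lambda\},\qquad J_j=\sigma_j^{T}(\nabla u_j\,x)-W_j(x,\nabla u_j)\,x,$$
$$H_j(r)=-\int_{Z_j}J_j\cdot\nabla\big[\psi(x/r)\big]\,dx.$$
The quantity $H_j$ is invariant under dilations of the domain. For the map $\ell\log|x|$, with $\Theta$ and $\Gamma$ the identity, one has $J=(1-\frac1n)|\ell|^n\,x/|x|^n$. Let $n'=n/(n-1)$. By bounded convergence,
$$H_j(1)\to k_n|c|^{n'},\qquad H_j(s_j)\to k_n|c'|^{n'},\tag{5.6}$$
with a dimensional constant $k_n>0$.

Let $\xi=(\psi(x)-\psi(x/s_j))\,x$. Since $\sigma_j:\nabla u_j=nW_j$,
$$\int_{Z_j}T_j[\xi]=H_j(s_j)-H_j(1).$$

Cover the annulus $\{s_j\le|x|\le2\}$ by balls $B(y_k,t_k/8)$ centred in it, with $t_k=|y_k|/2$ and boundedly many centres in each dyadic annulus. A partition of unity gives $\xi=\sum_k\xi_k$, with $\xi_k\in C_c^\infty(B(y_k,t_k/4))$ and $|\nabla\xi_k|\le C$. The balls $B(y_k,t_k)$ have bounded overlap and, for large $j$, lie in $B_3\setminus B_{r_j}$. Also $\sum_kt_k\le C$.

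Rescale each $B(y_k,t_k)$ with amplitude $A$. On this ball $t_k\le|x|\le3t_k$, so $Z_j$ becomes a set between $\{\tilde\rho\le C_*\}$ and $\{\tilde\rho\le\Lambda/A\}$. Thus (4.12) applies. Summing over $k$ and using $p_2>1$, we get
$$|H_j(1)-H_j(s_j)|\le C\sum_k\big(\mu_j(B(y_k,t_k))^{p_2}+t_k\kappa_j\big)\le C\mu_j(B_3\setminus B_{r_j})^{p_2}+C\kappa_j.$$

**Step 4: conclusion.** By (5.4), (5.5) and (5.6),
$$|c|^{n'}\le K_*^{n'}(1-\eta)^{\gamma n'}+C\eta^{p_2},$$
where $C$ depends only on $n$ and $m$. Taking the supremum over all limits and atoms gives
$$K_*^{n'}\big(1-(1-\eta)^{\gamma n'}\big)\le C\eta^{p_2}.$$
Divide by $\eta$ and let $\eta\to0$. Since $p_2>1$, we get $K_*=0$. ∎

## 6. Proof of Theorem 4

Apply Proposition 3.1 on every subball of $B_1$. It shows that $K\rho^n\,dx$ controls $u$ for some finite $K$. Let $K(u)\ge0$ be the least such constant. We claim that $K(u)=0$ if $\varepsilon_0$ is small enough.

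Otherwise there are solutions $u_j$ with $L_j\le1$, $\varepsilon_j+E_j\to0$ and $K(u_j)>0$. The measure $\mu_j=K(u_j)\rho_j^n\,dx$ controls $u_j$, but $\mu_j/2$ does not. So on some ball $B(x_j,r_j)\subset B_1$,
$$a_j(x_j,\tau r_j)>\tau^\alpha a_j(x_j,r_j)+\big(\tfrac12\mu_j(B(x_j,r_j))\big)^{1/\nu}.$$
Rescale this ball with amplitude $A_j=a_j(x_j,r_j)$. Since $0<A_j\le CE_j^{1/n}$, we have $\tilde L_j\to0$. Also $\tilde a_j(0,1)=1$ and
$$\tau^{-1}\ge\tilde a_j(0,\tau)>\tau^\alpha+\big(\tfrac12\tilde\mu_j(B_1)\big)^{1/\nu}.$$
Hence the rescaled sequence is admissible. By Lemma 5.1 and Proposition 5.3, it has a limit $v$ with
$$\Delta_nv=0,\qquad a_v(0,1)\le1,\qquad a_v(0,\tau)\ge\tau^\alpha.$$
This contradicts Lemma 2.1 with $\Xi=0$, and proves the claim.

So the zero measure controls $u$. If $u$ is not constant, apply Lemma 4.2 to $u/a(0,1)$, with $r_*=0$, at every point of $\overline B_{1/2}$. Campanato's characterization of Hölder spaces gives
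$$\|\nabla u\|_{C^{0,\beta}(B_{1/4})}\le Ca(0,1)\le CE^{1/n}.\qquad∎$$

## 7. Proofs of Theorem 1 and Corollary 2

**Interior points.** Choose coordinates with $g(0)=I$. Put
$$\Gamma=(\det g)^{1/(2n)}g^{-1/2},\qquad\Theta=I,\qquad f=\sqrt{\det g}\,F.$$
Then (1.1) and (1.2) give (2.1) and (2.2). A change of amplitude makes $L\le1$, and $\varepsilon+E$ is small on small balls. So Theorem 4 applies.

**Boundary points.** Use boundary normal coordinates on a half ball $B^+=B\cap\{x_n>0\}$, with $g(0)=I$. Let $\iota(x',x_n)=(x',-x_n)$. The matrix $\Gamma$ commutes with $\iota$, and its even extension is Lipschitz.

For $x\in B^+$ near $0$, Theorem 4 bounds the oscillation of $U$ on $B(x,x_n/8)$ by $C\|\nabla U\|_{L^n(B(x,x_n/2))}$. The Poincaré and trace inequalities then give
$$\operatorname{dist}(U(x),\mathcal N)\le C\|\nabla U\|_{L^n(B^+\cap B((x',0),2x_n))}.$$
After shrinking $B$, the image of $U$ is therefore as close to $\mathcal N$ as we wish.

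Let $P(y)$ be the orthogonal projection onto $T_y\mathcal N$. It is Lipschitz, and $|(I-P(y))(z-y)|\le C|z-y|^2$ for $y,z\in\mathcal N$. By (F3) there is a $C^{1,1}$ map $\mathcal R$ with
$$\mathcal R(y)=y,\qquad D\mathcal R(y)=2P(y)-I\qquad(y\in\mathcal N).$$
Near $\mathcal N$, the matrix $D\mathcal R$ is close to an orthogonal matrix.

On $B^+$ keep $u=U$, $\Theta=I$ and $f$. On $B^-=\iota(B^+)$ put $U^*=U\circ\iota$, $f^*=f\circ\iota$ and $\sigma_*=|\nabla U^*\Gamma|^{n-2}\nabla U^*\Gamma^2$. Define on $B^-$
$$u=\mathcal R(U^*),\qquad Q=D\mathcal R(U^*)^{-1},\qquad\Theta=(Q^TQ)^{1/2},\qquad f=Q^Tf^*-\sum_i(\partial_iQ)^T\sigma_*^i.$$
The traces of $u$ and $\Theta$ from the two sides agree, so both belong to $W^{1,n}(B)$. On $B^-$ we have
$$Q\nabla u=\nabla U^*,\qquad W(x,p)=\tfrac1n|Qp\,\Gamma|^n,\qquad\sigma=Q^T\sigma_*.$$
The bounds in (2.1) hold, with a constant that depends also on $\mathcal N$.

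For $\phi\in C_c^\infty(B)$, the map $\phi+(Q\phi)\circ\iota$ on $B^+$ has trace $2P(U)\phi$. It therefore lies in $\mathcal T_U$. Inserting it in (1.1) gives exactly $-\operatorname{div}\sigma=f$ on $B$.

It remains to check (2.2) on $B^-$. Since $\Theta^2=Q^TQ$ and $f^*\cdot\partial_kU^*=0$, its left side equals
$$\sum_i\sigma_*^i\cdot\big(\partial_kQ\,\partial_iu-\partial_iQ\,\partial_ku\big).$$
This vanishes. Indeed, $Q\,du=dU^*$ is closed and $Q,u\in W^{1,2}$, so $dQ\wedge du=0$ a.e.

Thus $u$ is a solution on $B$. Change the amplitude so that $L\le1$, and shrink $B$ so that $\varepsilon+E\le\varepsilon_0$. Theorem 4 shows that $u$, and hence $U$, is $C^{1,\beta}$ near $0$. This proves Theorem 1. ∎

**Proof of Corollary 2.** Part 1 is the case $F=0$. In part 3, the cross product is orthogonal to each $\partial_kU$.

In part 2, the left side of (1.1) vanishes, by definition, for all $\phi\in\mathcal T_U$ that are tangent to $\mathcal M$ along $U$. Let $P\in W^{1,n}$ be the projection onto $T_U\mathcal M$. For arbitrary $\phi\in\mathcal T_U$, test with $P\phi$. This gives (1.1) with
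$$F=-|dU|^{n-2}\sum_{i,j}g^{ij}(\partial_iP)\,\partial_jU.$$
Since $P\,dU=dU$ and $P(\partial_iP)P=0$, condition (1.2) holds. ∎

## 8. Proof of Theorem 3

By Theorem 1, $U$ is $C^{1,\beta}$ up to the boundary. In a smooth conformal boundary chart, $V=\partial_1U-i\partial_2U$ is holomorphic. On the real axis, $\partial_1U$ is tangent to $\mathcal N$ and $\partial_2U$ is normal. Hence, there,
$$\overline V=\mathsf RV,\qquad\mathsf R=2P(u)-I.$$

Let $X$ be $W^{j,p}(\mathbb R)$ or $C^{j,\delta}(\mathbb R)\cap L^p(\mathbb R)$, with $j\ge1$ and $1<p<\infty$. These are Banach algebras on which the projections $\Pi_\pm$ onto positive and negative frequencies are bounded. We claim that if $\mathsf R$ is locally in $X$ near $0$, then so is $V$.

Take real cutoffs $\zeta_0,\zeta_1$ with $\zeta_0=1$ near $0$ and $\zeta_1=1$ near $\operatorname{supp}\zeta_0$. After a dilation, $\mathsf R_1=\zeta_1(\mathsf R-\mathsf R(0))$ is as small as we wish in $X$. Put $V_0=\zeta_0V$. Then
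$$\Pi_-V_0=\zeta_0\Pi_-(\zeta_1V)+[\Pi_-,\zeta_0](\zeta_1V)\in X.$$
Indeed, deforming the contour in the Cauchy integral shows that $\Pi_-(\zeta_1V)$ is analytic near $\operatorname{supp}\zeta_0$. The commutator has a smooth kernel, and its values on $\zeta_1V$ are $O(1/|x|)$ together with all derivatives.

Apply $\Pi_+$ to $\overline{V_0}=\mathsf RV_0$ and use $\mathsf R(0)^2=I$. This gives
$$V_0+\mathsf R(0)\,\Pi_+(\mathsf R_1V_0)=\Pi_-V_0+\mathsf R(0)\,\overline{\Pi_-V_0}\in X.$$
The operator on the left is inverted by the same Neumann series in $L^p$ and in $X$. So $V_0\in X$, which proves the claim.

Suppose that $\mathcal N$ is $C^{k-1,1}$, so that $P\in C^{k-2,1}$. If $1\le j\le k-1$ and $u\in W^{j,p}$ for all $p<\infty$, then the same holds for $\mathsf R$. By the claim it holds for $u'=\operatorname{Re}V$. Induction from $j=1$ gives $u\in W^{k,p}$ for all $p<\infty$.

If $\mathcal N$ is $C^{k,\delta}$, we now know that $u\in C^{k-1,\delta}$, and hence that $\mathsf R\in C^{k-1,\delta}$. The claim gives $u\in C^{k,\delta}$. ∎
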